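\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage{xcolor}
\usepackage{mdframed}
\usepackage[colorlinks,linkcolor=red!60!black,citecolor=green!45!black]{hyperref}

\newmdenv[hidealllines=true,backgroundcolor=gray!20,innertopmargin=8pt,innerbottommargin=8pt]{wrapper}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\epsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\yo}{y^{\circ}}
\newcommand{\mb}{\overline{m}}
\newcommand{\runin}[1]{\medskip\noindent\textbf{#1}}
\SetKwFunction{Round}{Round}
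\SetKwFunction{Phase}{Phase}
\SetKwFunction{DensePhase}{DensePhase}
\SetKwProg{Fn}{function}{}{}

\title{Faster incremental $(1-\eps)$-approximate matching\\ in general weighted graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the incremental matching problem, the $m$ edges of an $n$-vertex graph arrive one at a time, and after each arrival we must hold a matching whose weight is at least $1-\eps$ times the optimum. For unweighted bipartite graphs, [Blikstad-Kiss ESA'23] achieved total time $O(m/\eps^5+n/\eps^6)$. For general weighted graphs, the best known bound is $O((m/\eps^3+n/\eps^6)\log^3 n)$ [Chen, November 2026].

We give a deterministic algorithm for general graphs with amortized update time $O(\eps^{-4}\log^2\eps^{-1})$, independent of $n$ and of the weights. On bipartite graphs the update time is $O(\eps^{-3}\log\eps^{-1})$. We also give a Las Vegas algorithm for general graphs with polynomially bounded weights whose expected total time is $O(m\eps^{-1}\log^{10}n)+n\cdot\poly(\log n/\eps)$. On sufficiently dense graphs, this lowers the dependence on $1/\eps$ from cubic to linear. The first algorithm extends to vertex deletions in unweighted graphs, with additive error $\eps n$.

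Both algorithms certify the current matching by a vector of vertex prices, and neither stores blossoms or a fractional matching. The first updates the prices by the perceptron rule. The second chooses them with a sampled logarithmic barrier, so that most edges seldom need to be read again.
\end{abstract}

\section{Introduction.}

A maximum matching can be computed in $O(m\sqrt n)$ time \cite{HK73,MV80}, and in bipartite graphs in $m^{1+o(1)}$ time \cite{CKLPGS22}. Stopping the classical algorithms early gives a $(1-\eps)$-approximation in $O(m/\eps)$ time. Duan and Pettie \cite{DP14} extended this to general weighted graphs at the cost of a factor $\log\eps^{-1}$. We study how close one can come to these linear bounds when the graph is revealed edge by edge.

\runin{Dynamic Model.}
A dynamic algorithm keeps an explicit matching $M$ while the graph $G$ changes. It is \emph{$\alpha$-approximate} if, after every update, the weight of $M$ is at least $\alpha$ times the maximum weight of a matching. For unweighted graphs it is \emph{$(1,\beta)$-approximate} if $|M|\ge\mu(G)-\beta$, where $\mu(G)$ is the maximum matching size. In the \emph{incremental} model the graph starts empty and edges are only inserted. All update times below are amortized. Some approximation seems necessary: under the OMv conjecture \cite{HKNS15}, exact incremental bipartite matching requires update time $n^{1-o(1)}$ \cite{Dah16}.

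\runin{Fully Dynamic Approximate Matching.}
When edges may also be deleted, periodic recomputation maintains a $(1-\eps)$-approximation in $O(\sqrt m/\eps^2)$ time per update \cite{GP13}. Despite recent progress \cite{Liu24,AKK25}, we know of no polynomial improvement for explicit matchings in dense graphs.

\runin{Partially Dynamic Matching Algorithms.}
Much more is possible with insertions alone. For bipartite graphs, Gupta \cite{Gup14} obtained update time $\poly(\log n/\eps)$; see also \cite{BKS23}. Grandoni et al.\ \cite{GLSSS19} obtained update time $(1/\eps)^{O(1/\eps)}$, also in general graphs. Blikstad and Kiss \cite{BK23} gave the first bound that is both polynomial in $1/\eps$ and independent of $n$: total time $O(m/\eps^5+n/\eps^6)$ for unweighted bipartite graphs. Weight reductions carry their result to weighted bipartite graphs with larger exponents \cite{BCDLST25,Che26a}. For bipartite graphs, total time $m^{1+o(1)}/\eps$ also follows from incremental minimum-cost flow \cite{CKLMP24}.

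For general graphs, the first update time of the form $\poly(\log n/\eps)$ is due to Chen \cite{Che26b}. Chen's algorithm is deterministic, allows polynomially bounded integer weights, and takes total time
\begin{equation}\label{eq:chen}
O\big((m\eps^{-3}+n\eps^{-6})\log^3 n\big).
\end{equation}
Unlike the bipartite bound of \cite{BK23}, this does not give constant update time for constant $\eps$.

\begin{wrapper}
\textbf{Question 1:} Is there an incremental $(1-\eps)$-approximate algorithm for general graphs whose update time is $\poly(1/\eps)$, with no dependence on $n$?
\end{wrapper}

The natural target for the dependence on $\eps$ is linear. Taking $\eps=1/n$ makes an unweighted algorithm exact, so by \cite{Dah16} an update time of $O(\eps^{-1+c})$ for a constant $c>0$ would refute the OMv conjecture.

\begin{wrapper}
\textbf{Question 2:} Can $m$ insertions into a general graph be processed in total time $O(m/\eps)$?
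\end{wrapper}

\subsection{Our Contribution}

Our main result answers Question 1. Throughout, $0<\eps\le 1/2$.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that maintains a $(1-\eps)$-approximate maximum weight matching of a general graph under $m$ edge insertions. After $O(n)$ initialization, its total update time is
\[
O\big(m\eps^{-4}\log^2\eps^{-1}\big).
\]
If the weights are integers in $[1,U]$, the total update time is also
\[
O\big(m\eps^{-3}\log\eps^{-1}+n\eps^{-6}\log\eps^{-1}\log(2U)\big).
\]
If the graph is promised to be bipartite, the total update time is $O(m\eps^{-3}\log\eps^{-1})$.
\end{theorem}

The first bound improves on \cite{BK23} at every density, and it requires neither bipartiteness nor unit weights. It is polynomially smaller than \eqref{eq:chen} on sparse graphs. The second bound is smaller than \eqref{eq:chen} at every density, by logarithmic factors, when $U$ and $1/\eps$ are polynomial in $n$.

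Our second result answers Question 2 for dense graphs, up to a polylogarithmic factor.

\begin{theorem}\label{thm:dense}
There is a randomized algorithm that maintains a $(1-\eps)$-approximate maximum weight matching of a general graph with integer weights in $[1,n^{O(1)}]$ under $m$ edge insertions, in expected total time
\[
O\big(m\eps^{-1}\log^{10}n\big)+n\cdot\poly(\log n/\eps).
\]
The approximation guarantee holds with certainty. The time bound holds even if the adversary sees all past random choices.
\end{theorem}

As far as we know, a leading term $m/\eps$ was not known for general graphs even up to $n^{o(1)}$ factors. We do not settle Question 2 in full. Theorem~\ref{thm:dense} is randomized, loses logarithmic factors, and has an additive term whose exponent is large and which we have not optimized. Also, the OMv bound above concerns $\eps\approx1/n$, so it does not prove optimality in the range where the first term dominates.

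Blikstad and Kiss also handle vertex deletions in bipartite graphs, with additive error $\eps n$ and total time $O(m/\eps^5+n/\eps^8)$. We improve this as well.

\begin{theorem}\label{thm:vertex}
There is a deterministic algorithm that maintains a $(1,\eps n)$-approximate matching of a general unweighted graph under edge insertions and vertex deletions in total time $O((n+m)\eps^{-4}\log\eps^{-1})$. On bipartite graphs the total time is $O((n+m)\eps^{-3})$.
\end{theorem}

\subsection{Our Techniques}

The matching only has to be recomputed when the optimum has grown by a factor $1+\Theta(\eps)$. We call the time between two recomputations a \emph{phase}. The difficulty is to notice when a phase should end. For this we maintain nonnegative vertex prices $y$, whose sum we denote by $|y|$.

\begin{wrapper}
\begin{definition}\label{def:value}
The \emph{residual weight} of an edge is $w^y(uv)=w(uv)-y_u-y_v$. For a matching $N$ and an edge set $E$, let
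\[
\phi_N(y)=|y|+w^y(N)=w(N)+\sum_{v\notin V(N)}y_v,
\qquad
F_E(y)=\max_{\text{matchings }N\subseteq E}\phi_N(y).
\]
\end{definition}
\end{wrapper}

For every $y\ge0$, the value $F_E(y)$ is an upper bound on the optimum. We want prices for which this bound is nearly tight and easy to verify. We verify it by running a static algorithm on a set $H$ of stored edges, and a one-pass $2$-approximation on all other edges. If the first check fails, we obtain a set of vertices whose prices are too high. If the second fails, we obtain a matching whose endpoints are priced too low. In both cases we move these prices by a small step and begin a new \emph{round}.

As long as the optimum has not grown, there are good prices $\yo$, and each step brings us closer to them. In a bipartite graph, the perceptron argument \cite{Nov62,Zin03} then bounds the number of rounds by $O(1/\eps^2)$. In a general graph, $\yo$ underpays the edges inside small blossoms, and a step along such edges goes the wrong way. However, the underpayment summed over \emph{all} edges is only $1/\eps$ times the optimum. We therefore move an edge into $H$ as soon as it has been used in one step. Each edge can then mislead us only once, and the bound of $O(1/\eps^2)$ rounds survives.

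The closest earlier work is \cite{Che26b}. It already splits each iteration into a near-exact problem on a sparse subgraph and a constant-factor problem on the rest, both under residual weights. There the sparse subgraph comes from a cut partition of a fractional matching, which our use-once rule replaces. Ignoring large blossoms is standard (see \cite{AG14}), and charging the errors of the comparison vector follows the analysis of the perceptron on inseparable data \cite{FS99}. Regularized vertex prices were also used recently for random-order streams \cite{FHM26}.

\runin{Towards Linear Dependence on $1/\eps$.}
The algorithm above reads every edge in every round. For Theorem~\ref{thm:dense} we read each edge only polylogarithmically often per phase, on average. The prices now minimize a convex potential that includes a logarithmic barrier on a random sample of the edges. This potential only grows, and it stays $O(\log n)$. It follows that the slack of a typical edge seldom changes by a noticeable \emph{fraction of itself}, although the prices may move a great deal. A data structure based on region growing \cite{LR99} and on scanning the smaller side \cite{ES81} finds these changes without reading the other edges.

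Tracking relative changes of slacks comes from interior point methods \cite{BLNPSSSW20}. Charging changes to a monotone regularized optimum appears in decremental matching \cite{JJST22,CST25}, and sampling constraints goes back to \cite{Cla95} and was used for matching in \cite{Ass24}.

\section{Preliminaries.}

\runin{Matching Notation.}
Graphs are simple, and weights are positive integers that fit in a machine word. We write $\mu_w(E)$ for the maximum weight and $\mu(E)$ for the maximum size of a matching in the edge set $E$. We write $V(N)$ for the set of endpoints of $N$, $y(S)=\sum_{v\in S}y_v$, and $x^+=\max(x,0)$. Note that $F_E(y)\ge\mu_w(E)$ and $F_E(y)\ge|y|$, and that $\phi_N$ is nondecreasing in each coordinate. We assume that $1/\eps$ is an integer and at least $10$. We prove error bounds of $O(\eps)$, and the theorems follow by rescaling $\eps$.

\begin{theorem}[Duan--Pettie \cite{DP14}]\label{thm:dp}
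A $(1-\eps)$-approximate maximum weight matching of a general graph with $m$ edges can be computed deterministically in $O(m\eps^{-1}\log\eps^{-1})$ time.
\end{theorem}

\begin{theorem}[Edmonds \cite{Edm65}]\label{thm:edmonds}
For every weighted edge set $E$ there are $\bar y\in\R^V_{\ge0}$ and numbers $z_B\ge0$, indexed by the odd sets $B\subseteq V$ with $|B|\ge3$, such that
\[
\bar y_u+\bar y_v+\sum_{B\ni u,v}z_B\ge w(uv)\quad\text{for all }uv\in E,
\qquad
|\bar y|+\sum_Bz_B\frac{|B|-1}{2}=\mu_w(E).
\]
If $E$ is bipartite, one can take $z=0$.
\end{theorem}

We also use the one-pass local-ratio algorithm \cite{PS17,GW19}. Its short proof is in Appendix~\ref{app}.

\begin{lemma}\label{lem:lr}
Given a stream of distinct edges with real weights $w'$, one can maintain a vector $p\in\R^V_{\ge0}$ and its sum $|p|$ in $O(1)$ time per edge, so that $p_u+p_v\ge w'(uv)$ for every edge read. At any moment, a matching $N$ of edges read with $w'(N)\ge|p|/2$ can be extracted in time linear in the number of edges read.
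\end{lemma}

\section{Incremental Approximate Matching.}\label{sec:algo}

We first describe a single phase, and then chain phases together to prove Theorem~\ref{thm:main}.

\subsection{Prices \& Rounds.}

A phase starts with an edge set $E$ and a nonempty matching $M\subseteq E$ of weight $W$. Inserted edges are added to $E$, and $M$ stays fixed. The following lemma provides the prices that we compare against. The algorithm never computes them.

\begin{lemma}\label{lem:comp}
If $\mu_w(E)\le(1+4\eps)W$, then there is $\yo\in\R^V_{\ge0}$ such that
\[
F_E(\yo)\le(1+6\eps)W
\qquad\text{and}\qquad
\sum_{e\in E}d(e)\le\frac{2W}{\eps},\quad\text{where } d(e):=\big(w^{\yo}(e)\big)^+ .
\]
If $E$ is bipartite, one can take $d=0$.
\end{lemma}

\begin{proof}
Take $\bar y$ and $z$ from Theorem~\ref{thm:edmonds}. Call $B$ \emph{small} if $|B|\le1/\eps$, and \emph{large} otherwise. Put $\yo_v=\bar y_v+\frac12\sum_{\text{large }B\ni v}z_B$. Then $d(uv)\le\sum_{\text{small }B\ni u,v}z_B$.

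A matching has at most $(|B|-1)/2$ edges inside $B$, and a large set satisfies $|B|\le(1+\eps)(|B|-1)$. Hence
\[
F_E(\yo)\le|\bar y|+\sum_{\text{large }B}z_B\frac{|B|}{2}+\sum_{\text{small }B}z_B\frac{|B|-1}{2}\le(1+\eps)\mu_w(E)\le(1+6\eps)W.
\]
A small set contains at most $|B|(|B|-1)/2\le\eps^{-1}(|B|-1)/2$ edges of $E$. So $\sum_e d(e)\le\mu_w(E)/\eps\le2W/\eps$. In the bipartite case $z=0$, and hence $d=0$.
\end{proof}

\runin{Overview.}
Algorithm~\ref{alg:phase} gives each vertex a cap $c_v$, which is the weight of its edge in $M$, or $0$ if $v$ is unmatched. Thus $\sum_vc_v=2W$. The price of $v$ stays in $[0,c_v]$ and moves in steps of $\eps c_v/2$. The routine \Round{} tests the current prices. It either returns a matching that shows how to correct them, or it reads all available edges and \emph{waits} for the next insertion. An update is finished when the algorithm next waits.

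\begin{algorithm}[ht]
\caption{One Phase}\label{alg:phase}
\DontPrintSemicolon
\Fn{\Round{$y,H,\text{stream}$}}{
 $N\gets$ a $(1-\eps)$-approximate maximum $w^y$-weight matching of $\{e\in H:w^y(e)>0\}$\;
 \lIf{$\phi_N(y)>(1+7\eps)W$}{\Return $(\textsf{lower},N)$}
 Start the algorithm of Lemma~\ref{lem:lr} with weights $w^y$\;
 \For{each edge $e$ of the stream, waiting whenever none is available}{
  Read $e$ and update $p$\;
  \lIf{$|p|>14\eps W$}{extract the matching $N$ and \Return $(\textsf{raise},N)$}
 }
}
\BlankLine
\Fn{\Phase{$M,E$}}{
 $W\gets w(M)$, \ $y\gets0$, \ $H\gets\emptyset$\;
 \For{$8/\eps^2+1$ rounds}{
  $(\textit{type},N)\gets$ \Round{$y,H$, the edges of $E\setminus H$ and then future insertions}\;
  \eIf{$\textit{type}=\textsf{lower}$}{
   $y_v\gets\max(0,\,y_v-\eps c_v/2)$ for all $v\in V(M)\setminus V(N)$\;
  }{
   $y_v\gets\min(c_v,\,y_v+\eps c_v/2)$ for all $v\in V(M)\cap V(N)$\;
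   $H\gets H\cup N$\tcp*{omitted for bipartite graphs}
  }
 }
}
\end{algorithm}

\runin{Running Time.}
Let $m'$ be the final size of $E$. A round takes $O(m'+|H|\eps^{-1}\log\eps^{-1})$ time, because $y$ is supported on $V(M)$ and $p$ is supported on $V(E)$. All numbers involved are integer multiples of $\eps/2$. Each round adds at most one matching to $H$, so a phase takes time
\begin{equation}\label{eq:phasetime}
O\big(m'\eps^{-2}+h\,\eps^{-3}\log\eps^{-1}\big),\qquad\text{where } h=\min\big(m',\,\mu(E)/\eps^2\big).
\end{equation}
For bipartite graphs $H$ stays empty, and we may take $h=0$.

\runin{Approximation Guarantee.}
We show that $M$ is nearly optimal whenever the algorithm waits, and that a phase ends only if the optimum has grown.

\begin{lemma}\label{lem:wait}
If \Round{} is waiting, and $Q$ is the set of edges that it has read, then $F_{H\cup Q}(y)\le(1+23\eps)W$. In particular, $\mu_w(E)\le(1+23\eps)W$ whenever \Phase{} waits.
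\end{lemma}

\begin{proof}
The matching $N$ computed on $H$ did not cause a return. So
\[
F_H(y)\le|y|+\frac{w^y(N)}{1-\eps}\le\frac{1+7\eps}{1-\eps}\,W\le(1+9\eps)W.
\]
Every matching in $Q$ has residual weight at most $|p|\le14\eps W$. Split a matching of $H\cup Q$ into its edges in $H$ and the others, and add the two bounds. When \Phase{} waits, $H\cup Q=E$.
\end{proof}

\begin{lemma}\label{lem:end}
If \Phase{} completes all its rounds, then $\mu_w(E)>(1+4\eps)W$ at that time.
\end{lemma}

\begin{proof}
Suppose not, and apply Lemma~\ref{lem:comp} to the final set $E$. Let $y^*_v=\min(\yo_v,c_v)$. We first show that this truncation loses little:
\begin{equation}\label{eq:lost}
|\yo|-|y^*|=\sum_v(\yo_v-c_v)^+\le6\eps W.
\end{equation}
Let $M_0$ consist of the edges of $M$ whose endpoints both satisfy $\yo_v\le c_v$. An edge $uv\in M\setminus M_0$ has $c_u=c_v=w(uv)$, and $\yo$ exceeds this value at one endpoint at least. Therefore $\yo_u+\yo_v-w(uv)\ge(\yo_u-c_u)^++(\yo_v-c_v)^+$. It follows that
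\[
\phi_{M_0}(\yo)=W+\sum_{v\notin V(M)}\yo_v+\sum_{uv\in M\setminus M_0}\big(\yo_u+\yo_v-w(uv)\big)\ge W+\sum_v(\yo_v-c_v)^+ .
\]
Since $\phi_{M_0}(\yo)\le(1+6\eps)W$, this proves \eqref{eq:lost}.

Consider the potential $\Pi=\sum_{v\in V(M)}(y_v-y^*_v)^2/c_v$, which is initially at most $2W$. A step adds $\xi\eps c_v/2$ to the price of each vertex in a set $S$, where $\xi=\pm1$, and then clips the result to $[0,c_v]$. Clipping does not increase $\Pi$, and $y_v=y^*_v=0$ outside $V(M)$. Hence the step decreases $\Pi$ by at least
\[
\eps\,\xi\big(y^*(S)-y(S)\big)-\eps^2W/2 .
\]
\begin{itemize}
\item In a \textsf{lower} step, $\xi=-1$ and $S=V\setminus V(N)$. Since $\phi_N(y^*)\le\phi_N(\yo)\le(1+6\eps)W$, we have
\[
y(S)-y^*(S)=\phi_N(y)-\phi_N(y^*)>\eps W.
\]
So $\Pi$ decreases by at least $\eps^2W/2$.
\item In a \textsf{raise} step, $\xi=1$, $S=V(N)$ and $w^y(N)\ge|p|/2>7\eps W$. By \eqref{eq:lost},
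\[
y^*(S)-y(S)\ge\yo(S)-y(S)-6\eps W=w^y(N)-w^{\yo}(N)-6\eps W>\eps W-d(N).
\]
So $\Pi$ decreases by at least $\eps^2W/2-\eps\,d(N)$.
\end{itemize}
In the general case, the matchings of the \textsf{raise} steps are edge-disjoint, because each one joins $H$ and is never streamed again. So their values $d(N)$ sum to at most $2W/\eps$. In the bipartite case $d=0$. After $r$ rounds we therefore have $0\le\Pi\le2W-r\eps^2W/2+2W$. This gives $r\le8/\eps^2$, a contradiction.
\end{proof}

\subsection{From Phases to the Full Algorithm.}

The number of phases depends on $n$ and on the weights. To keep it out of the running time, we forget edges once they are old.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Phase $0$ consists of the first insertion. Let $D=1+\lceil\ln(2/\eps)/\ln(1+\eps)\rceil=O(\eps^{-1}\log\eps^{-1})$. For $i\ge1$, phase $i$ starts with the set $E_i$ of edges inserted during phases $i-D,\dots,i-1$. It computes a $(1-\eps)$-approximate matching $M_i$ of $E_i$ by Theorem~\ref{thm:dp}, outputs it, and runs \Phase{$M_i,E_i$}. An insertion belongs to the phase in which it arrives. Let $W_i=w(M_i)$. Let $g_j$ be the optimum over all edges inserted in phases $0,\dots,j$, with $g_j=0$ for $j<0$.

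\begin{claim}\label{clm:window}
For every phase $i\ge1$: (a) $g_{i-1}\le2W_i$; (b) $W_i\ge(1+\eps)W_{i-1}$ if $i\ge2$; and (c) $g_{i-D}\le\eps W_i$.
\end{claim}

\begin{proof}
Statement (c) is trivial for $i<D$. For $i\ge D$ it follows from (a) and (b) for indices up to $i$, since $g_{i-D}\le2W_{i-D+1}\le2(1+\eps)^{-(D-1)}W_i\le\eps W_i$.

We prove (a) and (b) by induction. For $i=1$ we have $g_0=W_1$. Suppose that phase $i$ ends. Then $g_i>(1+4\eps)W_i$ by Lemma~\ref{lem:end}. The edges missing from $E_{i+1}$ were inserted in phases up to $i-D$, so (c) gives $W_{i+1}\ge(1-\eps)(g_i-\eps W_i)$. This is at least $(1-\eps)(1+3\eps)W_i\ge(1+\eps)W_i$. It is also at least $(1-\eps)^2g_i\ge g_i/2$.
\end{proof}

By (b), every update finishes. If it finishes in phase $i$, then Lemma~\ref{lem:wait} and (c) show that the optimum of the whole graph is at most $(1+23\eps)W_i+g_{i-D}\le(1+24\eps)W_i$.

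Let $m_i$ be the final size of $E_i$. Each edge lies in at most $D+1$ of these sets, so $\sum_im_i=O(m\eps^{-1}\log\eps^{-1})$. The cost of computing $M_i$ is dominated by \eqref{eq:phasetime}. Summing \eqref{eq:phasetime} with $h\le m_i$ gives the first bound of the theorem, and summing it with $h=0$ gives the bipartite bound.

For the remaining bound it suffices to show that $\sum_i\mu(E_i)=O(n\eps^{-1}\log(2U))$. Every completed phase has $\mu(E_i)\le g_i\le2W_{i+1}$. By (b), the phases with $W_{i+1}\le n$ contribute $O(n/\eps)$ in total. Since $W_{i+1}\le nU$, there are $O(\eps^{-1}\log(2U))$ other phases, and each contributes at most $n$.
\end{proof}

\section{Vertex Deletions.}

With additive error we can afford to postpone deletions, and only $O(1/\eps)$ phases are needed.

\begin{proof}[Proof of Theorem~\ref{thm:vertex}]
Add $n$ disjoint dummy edges on new vertices, and call the result the padded graph. At the start of a phase, let $E$ be the edge set of the current padded graph. Compute a $(1-\eps)$-approximate matching $M$ of $E$ and run \Phase{$M,E$}. Deleted vertices keep their edges in $E$ until the phase ends, and we end the phase early at its $\lceil\eps n\rceil$-th deletion. The output is $M$ without the dummy edges and without the edges at deleted vertices.

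We have $W\le3n/2$. By Lemma~\ref{lem:wait}, $\mu(G)+n\le\mu(E)\le W+35\eps n$ after every update. The output has at least $W-n-\eps n$ edges, so the additive error is at most $36\eps n$.

At most $1/\eps$ phases end early. Let $\nu_i\in[n,3n/2]$ be the optimum of the padded graph at the start of phase $i$, and let $k_i$ be the number of deletions in that phase. We always have $\nu_{i+1}\ge\nu_i-k_i$. If the phase completes its rounds, then Lemma~\ref{lem:end} gives
\[
\nu_{i+1}+k_i\ge(1+4\eps)(1-\eps)\nu_i\ge\nu_i+2\eps n.
\]
Since $\sum_ik_i\le n$, this happens $O(1/\eps)$ times. The time bounds now follow from \eqref{eq:phasetime} with $m'\le n+m$.
\end{proof}

\section{Linear Dependence on $1/\eps$ in Dense Graphs.}\label{sec:dense}

We now prove Theorem~\ref{thm:dense}. In this section, operations on real numbers (including $\exp$ and $\ln$) and biased coin flips have unit cost. We assume $\eps\ge1/n$, since otherwise $m\le n/\eps$ and Theorem~\ref{thm:main} already gives the bound. We abbreviate $(\log n/\eps)^{O(1)}$ by $\poly$.

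\subsection{Finding the Edges Whose Slack Has Moved.}

The following structure watches a set of edges while the prices change. One should think of $\Delta$ as the change in prices since the structure was built.

\begin{lemma}\label{lem:bucket}
There are $\gamma=\Theta(1/\log^2n)$, with $\gamma\le1/2$, and a deterministic data structure, called a \emph{bucket}, with the following behaviour. It is given an edge set $X$ and a scale $\lambda>0$, and then a sequence of vectors $\Delta\in\R^V$. After each vector it \emph{releases} some edges of $X$, each edge at most once, so that:
\begin{enumerate}
\item[(i)] every edge $uv$ that has not been released satisfies $|\Delta_u+\Delta_v|\le\lambda$ for the current vector;
\item[(ii)] with at most $|X|/2$ exceptions in total, an edge $uv$ is released only when $|\Delta_u+\Delta_v|\ge\gamma\lambda$.
\end{enumerate}
It takes $O(n\log^3n)$ time for initialization and for each vector, plus $O(|X|\log n)$ time in total.
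\end{lemma}

\begin{proof}
Create two nodes $v^+,v^-$ for each vertex $v$, at positions $\Delta_v$ and $-\Delta_v$ on the real line. Represent each edge $uv\in X$ by $u^+v^-$, for an arbitrary fixed order of its endpoints. The distance between its two nodes is then $|\Delta_u+\Delta_v|$. The \emph{volume} of a node is its degree in this representation of the initial set $X$. Discard the nodes of volume $0$. The total volume is $2|X|\le n^2$.

We maintain a partition of the nodes into groups such that both nodes of every unreleased edge lie in the same group. Initially there is one group. After each vector, we split groups until each of them spans an interval of length at most $\lambda$. This gives (i).

Let $\theta=1/(8\log_2n)$, let $J=\Theta(\log^2n)$ be the least integer with $(1+\theta)^{J-1}>n^2$, and let $\gamma=1/(2J)$. Suppose that a group $C$ spans $[\alpha,\beta]$ with $\beta-\alpha>\lambda$. The nodes strictly on one side of the midpoint have volume at most $\vol(C)/2$. By symmetry, assume that this is the left side. For $1\le i\le J$, let $C_i$ be the set of nodes of $C$ at positions less than $\alpha+i\gamma\lambda$. Then $\vol(C_1)\ge1$ and $\vol(C_J)\le\vol(C)/2$. So some $i<J$ satisfies $\vol(C_{i+1})\le(1+\theta)\vol(C_i)$. We make $C_i$ a new group, scan its incident edges, and release the unreleased ones that leave it.

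A released edge either has length at least $\gamma\lambda$ or has a node in $C_{i+1}\setminus C_i$. At most $\theta\vol(C_i)$ edges are of the second kind. Whenever a node is split off, the volume of its group at least halves, so this happens to it at most $2\log_2n$ times. Thus the sets that are split off have total volume at most $4|X|\log_2n$. This bounds the scanning time. It also bounds the number of exceptions by $4\theta|X|\log_2n=|X|/2$, which proves (ii).

Finally, for each vector we sort every group by position and compute prefix sums of the volumes. Splits keep the groups contiguous in this order, so each split can be located by $O(J)$ binary searches. There are at most $2n$ splits.
\end{proof}

\subsection{Stable Prices from a Sampled Barrier.}

We again work in phases, each with a fixed matching $M$. Within a phase we divide all weights by $w(M)$, so that $W=1$. Now $E$ contains all edges inserted so far. Prices lie in $Y=\{y\in\R^V_{\ge0}:|y|\le2\}$. For a sufficiently large constant $C_0$, set
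\begin{gather*}
\Gamma=2n/\eps+2,\qquad\Lambda=3\ln(2n+1)+2\ln\Gamma+4,\qquad R=\lceil100(\Lambda+1)/\eps^2\rceil+1,\\
\delta=1/(2R),\qquad K=\lceil C_0\,nR\,\eps^{-2}\ln n\rceil .
\end{gather*}
Thus $\Lambda=O(\log n)$, $R\le\poly$ and $K\le n\cdot\poly$. Let $\mb=2\max(|E|,K)$, where $|E|$ is measured at the start of the phase. If an insertion makes $|E|$ exceed $\mb$, we abandon the phase and start a new one with the same $M$.

\runin{The Sample.}
The sample $P$ starts empty. Every edge is \emph{registered} once per phase: first the existing edges in any order, and then the new edges as they arrive. To register $e=uv$, we first fix its \emph{tolerance}
\[
\tau_e=\frac{\eps}{n}+\frac{\eps\,(\deg_P(u)+\deg_P(v))}{4K}.
\]
We then flip a coin that shows heads with probability $K/\mb$. On heads we add $e$ to $P$, unless $|P|=2K$ already. Since degrees in $P$ only grow and sum to at most $4K$,
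\begin{equation}\label{eq:tol}
\sum_{e\in N}\tau_e\le2\eps\qquad\text{for every matching }N.
\end{equation}
We measure the slack of an edge in units of its tolerance:
\[
s_e(y)=-\frac{w^y(e)}{\tau_e},\qquad\sigma_e(y)=\max\big(s_e(y),-1\big)+2,\qquad\ell_e(y)=\ln\sigma_e(y).
\]
For $y\in Y$ we have $1\le\sigma_e(y)\le\Gamma$. We call $e$ \emph{violated} by $y$ if $s_e(y)<-1$.

\runin{The Potential.}
Let $b(s)=b_0(s)+R\cdot(-s)^+$, where
\[
b_0(s)=\begin{cases}\ln\dfrac{\Gamma}{s+2}&\text{if }s\ge-1,\\[2mm]\ln\Gamma-1-s&\text{if }s<-1.\end{cases}
\]
The function $b_0$ is convex and continuously differentiable. For $s\le\Gamma-2$ we have
\[
0\le b(s)\le\ln\Gamma+(R+1)(-s)^+ .
\]
Moreover, $b$ is $(R+1)$-Lipschitz, and $b(s)\ge R$ for $s<-1$.

As before, $H$ is the union of the matchings returned with type \textsf{raise}. We also keep the list $\cN$ of the matchings returned with type \textsf{lower}, all of which lie in $H$. Define
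\[
\Psi(y)=\sum_v\Big(y_v+\frac1n\Big)\ln(1+ny_v)+\frac1K\sum_{e\in P}b(s_e(y))+\eps\sum_{e\in H}\big(w^y(e)\big)^++\sum_{N\in\cN}\big(\phi_N(y)-1-6\eps\big)^+ .
\]
Every term is convex and nonnegative on $Y$. Hence $\Psi$ can only increase pointwise during a phase.

\begin{lemma}\label{lem:psibound}
If $\mu_w(P\cup H)\le1+4\eps$, then $\min_Y\Psi\le\Lambda$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:comp} to $P\cup H$. Then $\yo\in Y$, because $|\yo|\le1+6\eps$. At $\yo$, the first sum in $\Psi$ is at most $3\ln(2n+1)$. Since $|P|\le2K$ and $\tau_e\ge\eps/n$, the second term is at most
\[
2\ln\Gamma+\frac{R+1}{K}\cdot\frac n\eps\cdot\frac2\eps\le2\ln\Gamma+2.
\]
The third term is at most $2$, and the fourth is $0$.
\end{proof}

The next lemma is an application of mirror descent, and is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:solve}
There is a fixed set $Y_0\subseteq Y$ of size $\exp(O(n\log n))$, independent of $C_0$, with the following property. If at most $R$ matchings have been returned in the phase, then a point $y\in Y_0$ with $\Psi(y)\le\min_Y\Psi+\delta$ can be found deterministically in time $n\cdot\poly$.
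\end{lemma}

\runin{Overview.}
Algorithm~\ref{alg:dense} runs the same routine \Round{} as before, but does not show it all the edges. Each edge is either \emph{loose} or \emph{parked} in one bucket. A parked edge is known to be almost covered by the prices. An edge is loose when it is registered, and it becomes loose again when its bucket releases it. We write $E_t$, $P_t$ and $\Psi_t$ for $E$, $P$ and $\Psi$ at the start of iteration $t$, and $\Phi_t=\min_Y\Psi_t$.

\begin{algorithm}[ht]
\caption{One Phase for Dense Graphs}\label{alg:dense}
\DontPrintSemicolon
\Fn{\DensePhase{$M$}}{
 $P,H,\cN\gets\emptyset$; register all edges, and register each later insertion on arrival\;
 \For{$t=1,2,\dots$}{
  Find $y_t\in Y_0$ with $\Psi_t(y_t)\le\Phi_t+\delta$\;
  \If{$\Psi_t(y_t)>\Lambda+\delta$}{\Return a $(1-\eps)$-approximate matching of $P\cup H$ as the new $M$\;}
  Give the vector $y_t-y_a$ to each bucket built in an iteration $a<t$\;
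  $L_t\gets$ the loose edges that are violated by $y_t$\;
  \For{each integer $j$ for which the following set is nonempty}{
   Park the loose edges $e\notin L_t$ with $2^j\le\tau_e\sigma_e(y_t)<2^{j+1}$ in a new bucket of scale $2^j$\;
  }
  $(\textit{type},N)\gets$ \Round{$y_t,H$, the edges of $L_t\setminus H$ and then future insertions}\;
  \leIf{$\textit{type}=\textsf{lower}$}{append $N$ to $\cN$}{$H\gets H\cup N$}
 }
}
\end{algorithm}

\runin{Running Time.}
We first show that the prices cannot move unless the potential grows. Define the pseudometric $\dist_a$ on $Y$ by
\[
\dist_a(y,y')^2=\frac16\|y-y'\|_1^2+\frac1{3K}\sum_{e\in P_a}\min\big(1,|\ell_e(y)-\ell_e(y')|\big)^2 .
\]

\begin{lemma}\label{lem:stable}
For iterations $a\le a'\le R+1$, we have $\dist_a(y_a,y_{a'})^2\le2(\Phi_{a'}-\Phi_a+2\delta)$.
\end{lemma}

\begin{proof}
Let $x$ minimize $\Psi_a$ over $Y$. We claim that
\begin{equation}\label{eq:growth}
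\Psi_a(y)-\Phi_a\ge\dist_a(x,y)^2\qquad\text{for all }y\in Y.
\end{equation}
Write $\Psi_a=f+r$, where $f$ consists of the first sum and the terms $b_0(s_e)/K$. Then $f$ is differentiable and $r$ is convex. Optimality of $x$ along the segment to $y$ gives $r(y)-r(x)\ge-\langle\nabla f(x),y-x\rangle$. So the left side of \eqref{eq:growth} is at least the Bregman divergence $f(y)-f(x)-\langle\nabla f(x),y-x\rangle$. We bound this divergence term by term.

The first sum has a diagonal Hessian with entries $1/(y_v+1/n)$, and $\sum_v(y_v+1/n)\le3$ on $Y$. By Cauchy--Schwarz, its divergence is at least $\|y-x\|_1^2/6$.

The divergence of $b_0$ from $s$ to $s'$ is $\int_s^{s'}(s'-u)\,b_0''(u)\,du$. As $b_0''$ vanishes below $-1$, this integral does not increase when $s$ and $s'$ are replaced by $\max(s,-1)$ and $\max(s',-1)$. For $s=s_e(x)$ and $s'=s_e(y)$, it then equals $\exp(\zeta)-1-\zeta$ with $\zeta=\ell_e(y)-\ell_e(x)$. This is at least $\min(1,|\zeta|)^2/3$, which proves \eqref{eq:growth}.

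Now $\Psi_a(y_a)\le\Phi_a+\delta$ and $\Psi_a(y_{a'})\le\Psi_{a'}(y_{a'})\le\Phi_{a'}+\delta$. The lemma follows from \eqref{eq:growth} and the inequality $\dist_a(y_a,y_{a'})^2\le2\dist_a(x,y_a)^2+2\dist_a(x,y_{a'})^2$.
\end{proof}

\begin{lemma}\label{lem:rounds}
A phase calls \Round{} at most $R$ times.
\end{lemma}

\begin{proof}
Suppose that the call in iteration $t\le R$ returns $N$. We show that $\Phi_{t+1}\ge\Phi_t+\eps^2/100$. Note that $\delta\le\eps^2/200$.

If $\|y_{t+1}-y_t\|_1\ge\eps/2$, then Lemma~\ref{lem:stable} gives $\Phi_{t+1}-\Phi_t\ge\eps^2/48-2\delta\ge\eps^2/100$.

Otherwise, consider the term that $N$ adds to $\Psi$. For type \textsf{lower}, it exceeds $\eps$ at $y_t$ and is $1$-Lipschitz in the $\ell_1$ norm. For type \textsf{raise}, $N$ is disjoint from the previous $H$, so the term exceeds $7\eps^2$ at $y_t$ and is $\eps$-Lipschitz. In both cases it is at least $\eps^2$ at $y_{t+1}$. Hence $\Phi_{t+1}+\delta\ge\Psi_{t+1}(y_{t+1})\ge\Phi_t+\eps^2$.

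After $R$ calls have returned, $\Phi_{R+1}\ge R\eps^2/100>\Lambda+\delta$, and so the phase ends.
\end{proof}

These two lemmas concern only the sampled edges. The next one transfers bounds from $P$ to $E$. Let $\gamma'=\gamma/(8\log_2(2R))$, so that $1/\gamma'=O(\log^3n)$. A \emph{test} is a property of edges $e$ of one of two forms: ``$e$ is violated by $y$'', or ``$|\ell_e(y)-\ell_e(y')|\ge\gamma'$'', where $y,y'\in Y_0$.

\begin{lemma}\label{lem:sample}
Conditioned on any history before the phase, the following holds with probability at least $1-1/R$. For every test $T$ and every iteration $t$,
\[
\big|\{e\in E_t:e\text{ satisfies }T\}\big|\le\frac{2\mb}{K}\,\big|\{e\in P_t:e\text{ satisfies }T\}\big|+\frac{\mb}{R}.
\]
\end{lemma}

\begin{proof}
At most $\mb$ coins are flipped. So, except with probability $\exp(-K/3)$, at most $2K$ of them show heads, and then $P$ contains every edge whose coin shows heads.

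Fix a test $T$. Whether an edge satisfies $T$ is determined before its coin is flipped. Hence the coins of the edges that satisfy $T$, padded with extra coins if necessary, form an independent sequence. If the inequality fails for $T$, then for some $i$ with $\mb/R\le i\le\mb$, fewer than $iK/(2\mb)$ of the first $i$ coins in this sequence show heads. For each $i$, the Chernoff bound shows that this has probability at most $\exp(-K/(8R))\le\exp(-C_0n\ln n/8)$. There are $\exp(O(n\log n))$ pairs $(T,i)$, so a union bound completes the proof when $C_0$ is large.
\end{proof}

\begin{lemma}\label{lem:densetime}
A phase takes expected time $O(\mb\log^9n)+n\cdot\poly$.
\end{lemma}

\begin{proof}
We have $\eps/n\le\tau_e\sigma_e(y_t)\le3$, so each iteration builds $O(\log n)$ buckets. By Lemmas~\ref{lem:solve} and~\ref{lem:rounds}, finding the prices, the static matching computations and the per-vector costs of the buckets take $n\cdot\poly$ time together. Let $Z$ be the total number of times that an edge is parked, and let $A=\sum_t|L_t|$. All remaining work takes $O((\mb+A+Z)\log n)$ time. We always have $A,Z\le R\mb$, so the failure event of Lemma~\ref{lem:sample} adds only $O(\mb\log n)$ to the expectation. Assume from now on that the conclusion of that lemma holds.

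\emph{Violated edges.} If iteration $t$ calls \Round{}, then $\Psi_t(y_t)\le\Lambda+1$. Each violated edge of $P_t$ contributes at least $R/K$ to this value, so there are at most $K(\Lambda+1)/R$ of them. By Lemma~\ref{lem:sample}, $|L_t|\le(2\Lambda+3)\mb/R$. Thus $A=O(\mb\log n)$.

\emph{Released edges.} Call a release \emph{genuine} if it is not one of the exceptions in Lemma~\ref{lem:bucket}(ii), and let $Z'$ be the number of genuine releases. An edge must be released before it is parked again. So $Z\le\mb+Z/2+Z'$, that is, $Z\le2\mb+2Z'$.

Suppose that $e$ is parked in iteration $a$ and genuinely released in iteration $a'$. The scale of its bucket exceeds $\tau_e\sigma_e(y_a)/2$, so
\[
|s_e(y_{a'})-s_e(y_a)|\ge\gamma\,\sigma_e(y_a)/2.
\]
There are at most $A$ such releases with $e\in L_{a'}$. In every other case, $\sigma_e=s_e+2$ at both $y_a$ and $y_{a'}$, and therefore $|\ell_e(y_{a'})-\ell_e(y_a)|\ge\ln(1+\gamma/2)\ge\gamma/4$.

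Split $[a,a']$ into at most $2\log_2(2R)$ dyadic intervals, that is, intervals of the form $[i2^k,(i+1)2^k]$. Across one of them, say $[t,t']$, the value $\ell_e$ changes by at least $\gamma'$. Also $e\in E_t$, because $t\ge a$. Charge the release to the pair $(e,[t,t'])$. The parking periods of one edge have disjoint interiors, so no pair is charged twice.

By Lemma~\ref{lem:stable}, at most $6K(\Phi_{t'}-\Phi_t+2\delta)/\gamma'^2$ edges of $P_t$ satisfy $|\ell_e(y_t)-\ell_e(y_{t'})|\ge\gamma'$. By Lemma~\ref{lem:sample}, the interval $[t,t']$ is therefore charged at most
\[
\frac{12\,\mb}{\gamma'^2}\,(\Phi_{t'}-\Phi_t+2\delta)+\frac{\mb}{R}
\]
times. All charged intervals lie within the iterations that call \Round{}, where $0\le\Phi_t\le\Lambda+1$. Summed over the intervals of one length, the differences $\Phi_{t'}-\Phi_t$ give at most $\Lambda+1$, and the terms $2\delta$ give at most $1$. There are at most $\log_2(2R)$ lengths and at most $2R$ intervals. Hence
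\[
Z'\le A+\frac{12\,\mb\,(\Lambda+2)\log_2(2R)}{\gamma'^2}+2\mb=O(\mb\log^8n).\qedhere
\]
\end{proof}

\runin{Approximation Guarantee.}
Suppose that the algorithm waits in iteration $t$, and that $e$ is currently parked, having been parked in iteration $a\le t$. By Lemma~\ref{lem:bucket}(i), the residual weight of $e$ has changed by at most $\tau_e\sigma_e(y_a)$ since then. So
\[
s_e(y_t)\ge s_e(y_a)-\sigma_e(y_a)=-2,
\]
which means that $w^{y_t}(e)\le2\tau_e$. By \eqref{eq:tol}, the parked edges of any matching have total residual weight at most $4\eps$. Every other edge lies in $H$ or has been read by the current call to \Round{}. Lemma~\ref{lem:wait} now gives
\begin{equation}\label{eq:denseapx}
\mu_w(E)\le F_E(y_t)\le1+27\eps .
\end{equation}
This holds for every outcome of the coins.

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
Let $M$ initially consist of the first edge, and run \DensePhase{} repeatedly. By \eqref{eq:denseapx}, $M$ is $(1-27\eps)$-approximate after every update.

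If a phase returns in iteration $t$, then $\Phi_t>\Lambda$. So $\mu_w(P\cup H)>1+4\eps$ by Lemma~\ref{lem:psibound}, and the weight of $M$ grows by a factor of at least $(1-\eps)(1+4\eps)\ge1+\eps$. As the weights are polynomially bounded, this happens $O(\eps^{-1}\log n)$ times. A phase is abandoned only when the number of edges has doubled, which happens $O(\log n)$ times. Every phase has $\mb\le2m+n\cdot\poly$. Summing the bound of Lemma~\ref{lem:densetime} over all phases proves the theorem.
\end{proof}

\appendix
\section{Omitted Proofs}\label{app}

\runin{The Local-Ratio Algorithm.}

\begin{proof}[Proof of Lemma~\ref{lem:lr}]
Start with $p=0$ and an empty stack. On reading $e=uv$, compute $g_e=w'(e)-p_u-p_v$. If $g_e>0$, push $e$ and add $g_e$ to both $p_u$ and $p_v$. Then $p_u+p_v\ge w'(e)$ holds from this point on, and $|p|$ is twice the sum of the gains $g_e$ on the stack.

To extract $N$, go through the stack from the newest edge to the oldest, and keep each edge that is disjoint from those already kept. For a stack edge $e$, the weight $w'(e)$ equals $g_e$ plus the gains of the older stack edges adjacent to $e$. Every stack edge is in $N$ or is adjacent to a newer edge of $N$. So $w'(N)$ is at least the sum of all the gains, which is $|p|/2$.
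\end{proof}

\runin{Minimizing the Potential.}
We use the following guarantee of entropic mirror descent \cite{BT03}. Let $f$ be convex on the probability simplex in dimension $k\ge2$, with an oracle for subgradients of $\ell_\infty$ norm at most $\kappa$. Then a point within $\delta$ of the minimum value can be found deterministically in $O(1+\kappa^2\delta^{-2}\log k)$ iterations. Each iteration uses one evaluation of $f$ and of a subgradient, and $O(k)$ further operations.

\begin{proof}[Proof of Lemma~\ref{lem:solve}]
We bound the coordinate at $v$ of a subgradient of $\Psi$, computed term by term. The first sum contributes at most $1+\ln(2n+1)$. The last two sums contribute at most $R$ together, since they come from at most $R$ matchings.

For the barrier, the first sampled edge at $v$ has $\tau_e\ge\eps/n\ge\eps/K$. For $i\ge2$, the $i$-th sampled edge at $v$ has $\tau_e\ge\eps(i-1)/(4K)$. The barrier therefore contributes at most
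\[
\frac{R+1}{K}\sum_{e\in P,\ e\ni v}\frac1{\tau_e}\le\frac{R+1}{\eps}\Big(1+4\sum_{i=1}^{n}\frac1i\Big).
\]
Thus these subgradients have $\ell_\infty$ norm at most some $\kappa=O(R\eps^{-1}\log n)$, which does not depend on $K$.

The value of $\Psi$ and a subgradient can be computed in $O(K+nR)$ time. After adding a slack coordinate, $Y$ is a simplex scaled by $2$. So mirror descent finds a point within $\delta/2$ of the minimum in time $n\cdot\poly$.

Let $Y_0$ consist of the points of $Y$ whose coordinates are multiples of $\delta/(2n\kappa)$. Rounding down to $Y_0$ changes $\Psi$ by at most $\delta/2$. Finally, $|Y_0|\le(4n\kappa/\delta+1)^n=\exp(O(n\log n))$, because $\eps\ge1/n$.
\end{proof}

\end{document}
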